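\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{mathpazo}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{fct}[teo]{Fact}
\newtheorem{teoalpha}{Theorem}
\renewcommand{\theteoalpha}{\Alph{teoalpha}}
\newtheorem{coralpha}[teoalpha]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}

\DeclareMathOperator{\coniveau}{N}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\A}{A}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\def\cx{{\mathbb C}}
\def\rat{{\mathbb Q}}
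\def\integ{{\mathbb Z}}
\def\pH{{}^{\mathfrak p}\mathcal H}
\def\ptau{{}^{\mathfrak p}\tau}

\title[Irregular threefolds of geometric genus zero]{Irregular threefolds of geometric genus zero satisfy the generalized Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mazur has asked whether the third cohomology of a smooth projective threefold of geometric genus zero comes from an abelian variety over its field of definition. By work of Achter, Casalaina-Martin and Vial, this would follow from the generalized Hodge conjecture. We prove that conjecture for all such threefolds that are irregular or have a Gorenstein minimal model, and in particular for all those with nef canonical bundle. This is deduced from a theorem, valid in every dimension, on correspondences relative to a morphism to an abelian variety. We also obtain the Hodge conjecture for fourfolds of geometric genus zero and Albanese dimension at least two, and cases of the generalized Bloch conjecture in every dimension.
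\end{abstract}

\maketitle

Let $X$ be a connected complex projective manifold of dimension $n$. We write $p_g(X)=h^{n,0}(X)$ for its geometric genus and $q(X)=h^{1,0}(X)$ for its irregularity. The \emph{Albanese dimension} of $X$ is the dimension of its image in $\Alb(X)$; it is \emph{maximal} if it equals $n$. The first step of the \emph{coniveau filtration} is
$$\coniveau^1H^k(X,\rat):=\sum\ker\big(H^k(X,\rat)\to H^k(X\setminus D,\rat)\big),$$
where $D$ runs over the divisors of $X$. It is a sub-Hodge structure with no component of type $(k,0)$. Grothendieck's generalized Hodge conjecture \cite{Gro} predicts that it is the largest one, and in particular that
\begin{equation*}\tag{$*$}\label{E:star}
p_g(X)=0\quad\Longrightarrow\quad H^n(X,\rat)=\coniveau^1H^n(X,\rat).
\end{equation*}
The generalized Bloch conjecture predicts more: if $p_g(X)=0$, then $\CH_0(X)$ should be supported on a divisor. For surfaces, \eqref{E:star} is the Lefschetz theorem on $(1,1)$-classes. For threefolds it is open. There it says that the Abel--Jacobi map
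$$\psi^2:\A^2(X)\longrightarrow J^3(X),$$
from algebraically trivial one-cycles to the Griffiths intermediate Jacobian, is surjective.

Suppose that $X$ is a threefold with $p_g=0$ defined over a field $K\subseteq\cx$. Mazur \cite{Maz} asked whether its third $\ell$-adic cohomology is, up to a twist, the Tate module of an abelian variety over $K$. Achter, Casalaina-Martin and Vial proved that the image of the Abel--Jacobi map on algebraically trivial cycles always descends to $K$ \cite{ACMVdmij}, and that so does Walker's integral refinement of it \cite{Walker,ACMVwalker}. Thus \eqref{E:star} is the missing step. It is known for uniruled threefolds \cite{BS}, and Mazur's question was answered for these in \cite[Cor.~C]{ACMVdmij}. Other known cases of the generalized Hodge conjecture rest on a special description of the variety, as for quintic threefolds with an involution \cite{Voi} or, recently, for CM abelian varieties \cite{OAI}.
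\medskip

Our first result requires no such description. By a \emph{Gorenstein minimal model} of $X$ we mean a birational projective variety with Gorenstein terminal singularities and nef canonical class. The subscript $\tau$ denotes the torsion-free quotient.

\begin{teoalpha}[Threefolds of geometric genus zero]\label{T:threefolds}
Let $X$ be a smooth projective geometrically connected threefold over a field $K\subseteq\cx$, with $p_g(X)=0$. Assume that $q(X)>0$, or that $X_\cx$ has a Gorenstein minimal model. Then the generalized Hodge conjecture holds for $X_\cx$. The map $\psi^2$ is onto $J^3(X_\cx)$, which has a model $J$ over $K$ such that, for all primes $\ell$,
$$T_\ell J\simeq H^3_{\mathrm{\acute et}}(X_\cx,\integ_\ell(2))_\tau$$
as representations of $\Aut(\cx/K)$.
\end{teoalpha}

In particular Mazur's question has a positive answer for every smooth threefold with nef canonical bundle.
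\medskip

Theorem~\ref{T:threefolds} is derived in \S\ref{SS:Mazur} from our main result, which holds in all dimensions. Let $f:X\to A$ be a morphism to an abelian variety. A \emph{correspondence over $A$} is a $\rat$-linear combination of $n$-dimensional subvarieties of $X\times_AX$. The diagonal is one, and for it the hypothesis below reads $p_g(X)=0$.

\begin{teoalpha}[Correspondences over an abelian variety]\label{T:main}
Let $X$ be a connected complex projective manifold of dimension $n$, let $f:X\to A$ be a morphism to an abelian variety, and set $r=n-\dim f(X)$. Let $\Gamma$ be a correspondence over $A$ such that $\Gamma^*H^{n,0}(X)=0$.
\begin{enumerate}
\item If $r\le2$, then $\Gamma^*H^n(X,\rat)\subseteq\coniveau^1H^n(X,\rat)$.
\item If $r=1$, then for all $y$ in a dense open subset of $f(X)$, and all zero-cycles $z$ on $f^{-1}(y)$ having degree zero on each component, one has $\Gamma_*z=0$ in $\CH_0(X)_\rat$.
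\item If $r=0$, then $\Gamma_*\CH_0(X)_\rat=0$. If $f$ is finite, then $\Gamma=0$ in $\CH^n(X\times X)_\rat$.
\end{enumerate}
\end{teoalpha}

Part (1) is proved in \S\ref{SS:coniveau}. It holds for any $r$, provided the very general fiber satisfies the generalized Hodge conjecture in degree $r$ and coniveau one. Parts (2) and (3) are proved in \S\ref{S:cycles}.
\medskip

We give three further applications. The first is to the usual Hodge conjecture, which for uniruled fourfolds is due to Conte and Murre \cite{CM}.

\begin{coralpha}[The Hodge conjecture for some fourfolds]\label{C:Hodge}
Let $X$ be a smooth complex projective fourfold with $p_g(X)=0$. Assume that $X$ has Albanese dimension at least two, or that $K_X$ is nef and $q(X)\ge2$. Then $H^4(X,\rat)=\coniveau^1H^4(X,\rat)$, and the Hodge conjecture holds for $X$.
\end{coralpha}

The second is to the generalized Bloch conjecture.

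\begin{coralpha}[Zero-cycles]\label{C:Bloch}
Let $g:X\to Z$ be a surjective morphism of connected complex projective manifolds, with $Z$ of maximal Albanese dimension. Assume that
\begin{enumerate}
\item $g$ is generically finite and $p_g(X)=p_g(Z)$, or
\item the general fiber of $g$ is a connected curve and $p_g(X)=0$.
\end{enumerate}
Then $g_*:\CH_0(X)_\rat\to\CH_0(Z)_\rat$ is an isomorphism. In case (1), if $X\to\Alb(Z)$ is finite, then $g$ induces an isomorphism of rational Chow motives.

In particular, if $X$ has maximal Albanese dimension and $p_g(X)=1$, then $\CH_0(X)\simeq\CH_0(\Alb(X))$.
\end{coralpha}

For surfaces, case (2) is the irregular case of the theorem of Bloch, Kas and Lieberman \cite{BKL}. The assertion on motives applies to every projective manifold with the rational cohomology ring of a torus; see \cite{DJL} for these. Jiang and Yin \cite{JY} had computed the Chow ring of those that are abelian covers of an abelian variety, allowing quotient singularities.

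The third application concerns the Walker Abel--Jacobi map $\psi^p_W:\A^p(X)\to J^{2p-1}_W(X)$.

\begin{coralpha}\label{C:Walker}
Let $X$ be a connected complex projective manifold of dimension $n\ge2$, with $p_g(X)=0$ and Albanese dimension $n-1$. Then $\CH_0(X)$ is supported on a divisor. If $n=3$, homological and algebraic equivalence agree on $\CH^2(X)$. If $n=4$, then $\psi^3_W$ is bijective on torsion and is universal among regular homomorphisms.
\end{coralpha}

The main input is the Chen--Jiang decomposition of $f_*\omega_X$ \cite{CJ,PPS}. We use it to show that a simple summand of the middle cohomology of the fibers which carries top forms on the fibers, but none on $X$, is given by nontrivial characters along the cosets of an abelian subvariety (Proposition~\ref{P:twisted}). This is a variant of the structure theorems for perverse sheaves and Hodge modules of Euler characteristic zero \cite{Wei,Sch,PPS}, in which the hypothesis bears on one Hodge piece only. We then kill such a summand by translating it by torsion points, an idea taken from \cite{BKL} and \cite{JY}. Arapura \cite{Ara} had earlier obtained cases of the Hodge conjecture for fibered varieties from vanishing results for pieces of the Leray filtration.

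We do not settle Mazur's question, or \eqref{E:star}, for all threefolds. The non-uniruled threefolds with $p_g=q=0$ are out of reach of this method; see \S\ref{SS:remarks}.

\section{Variations of Hodge structure without top forms}

\subsection{An elementary fact}
The following is well known.

\begin{fct}\label{F:torsion}
If $t$ is a torsion point of a complex abelian variety $B$, then $[t]=[0]$ in $\CH_0(B)_\rat$.
\end{fct}

Indeed, $[t]-[0]$ is nilpotent for the Pontryagin product \cite{Blo}. It also lies in a quotient of the group algebra over $\rat$ of a finite abelian group, and such a quotient is reduced.

\subsection{Summands of the direct image of the canonical bundle}\label{SS:setup}
Until the end of \S\ref{S:cycles} we fix $f:X\to A$ as in Theorem~\ref{T:main}. We set $Y=f(X)$ and $m=\dim Y$, so that $r=n-m$. We let $U\subseteq Y$ be a smooth dense Zariski open subset such that $X_U:=f^{-1}(U)\to U$ is smooth, and we shrink $U$ freely. The fibers $X_y$ may be disconnected. The local system
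$$V:=R^rf_*\rat|_U$$
underlies a polarizable variation of Hodge structure of weight $r$, and $f_*\omega_X|_U=\omega_U\otimes F^rV$. Both the variation and the local system are semisimple \cite[\S4.2]{Del}.

Let $\Gamma$ be a correspondence over $A$. After shrinking $U$, the components of $\Gamma$ that dominate $Y$ are flat over $U$, and the others lie over $Y\setminus U$. The $r$-cycles $\Gamma_y$ on $X_y\times X_y$ then define an endomorphism $\gamma=(\Gamma_y^*)_y$ of the variation $V$.

\begin{lem}\label{L:L2}
The action on $f_*\omega_X|_U$ of any endomorphism $e$ of the variation $V$ extends uniquely to $f_*\omega_X$. For $e=\gamma$, the induced endomorphism of $H^0(X,\omega_X)$ is $\Gamma^*$.
\end{lem}

\begin{proof}
Uniqueness holds because $f_*\omega_X$ is torsion-free on $Y$. The adjoint $e^\dagger$ of $e$ for a polarization is flat, and is also the adjoint of $e$ for the Hodge metric. Hence $\operatorname{tr}(e^\dagger e)$ is constant, and $e$ has bounded operator norm on $U$.

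Let $O\subseteq A$ be open in the classical topology. A holomorphic $n$-form on $f^{-1}(O\cap U)$ extends to $f^{-1}(O)$ if and only if it is square integrable over the preimage of each compact subset of $O$. By Fubini's theorem, this is the square integrability of the corresponding section of $\omega_U\otimes F^rV$ for the Hodge metric. It is therefore preserved by $e$, and the extension so obtained is algebraic by GAGA.

Finally, a component of $\Gamma$ acts on $n$-forms by pull-back along the second projection followed by trace along the first. Both commute with multiplication by $m$-forms pulled back from open subsets of $U$. This gives the last assertion.
\end{proof}

For a subvariation $T\subseteq V$, let $S(T)\subseteq f_*\omega_X$ be the subsheaf of sections that lie in $\omega_U\otimes F^rT$ over $U$. It is the image of any projector onto $T$, so it is a direct summand of $f_*\omega_X$.

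We use the following theorem, which for generically finite $f$ is due to Chen and Jiang \cite{CJ}.

\begin{teo}[{Pareschi--Popa--Schnell, \cite[Thm.~A]{PPS}}]\label{T:CJ}
The sheaf $f_*\omega_X$ is a finite direct sum of sheaves $\pi^*G\otimes P$, where $\pi:A\to A/B$ is the quotient by an abelian subvariety, $G$ is an M-regular coherent sheaf on $A/B$, and $P\in\Pic^0(A)$ has finite order.
\end{teo}

We need just two properties of M-regular sheaves. First, their direct summands are M-regular, by definition. Second, if $G\ne0$ is M-regular, then $H^0(G\otimes Q)\ne0$ for every $Q\in\Pic^0(A/B)$. Indeed $G$ is continuously globally generated \cite[Prop.~2.13]{PP}, so this holds for a dense set of $Q$, and hence for all $Q$ by semicontinuity.

\subsection{Twisted local systems}
For a character $\rho:\pi_1(A)\to\cx^*$, we write $\cx_\rho$ for the associated local system on $A$, and also for its restrictions.

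\begin{dfn}\label{D:twisted}
A $\rat$-local system $T$ on $U$ is \emph{twisted} if there is an abelian subvariety $B\subseteq A$ with $Y+B=Y$ such that, after shrinking $U$,
$$T_\cx\simeq\bigoplus_i\cx_{\rho_i}\otimes\pi^*M_i.$$
Here $\pi:A\to A/B$ is the quotient map, the $M_i$ are local systems on $\pi(U)$, and the $\rho_i$ are characters of $\pi_1(A)$ of finite order that are nontrivial on $\pi_1(B)$.
\end{dfn}

As $Y\to\pi(Y)$ is a $B$-torsor, $\pi(U)$ is smooth and open in $\pi(Y)$. The dual of a twisted local system is twisted.

\begin{pro}\label{P:twisted}
Let $T\subseteq V$ be a simple subvariation with $F^rT\ne0$. If $H^0(A,S(T))=0$, then $T$ is twisted.
\end{pro}

\begin{proof}
We first find $B$. The sheaf $S(T)$ is a nonzero direct summand of $f_*\omega_X$. By Theorem~\ref{T:CJ} and the Krull--Schmidt theorem \cite{Ati}, it shares an indecomposable summand with one of the sheaves $\pi^*G\otimes P$. Since $\pi_*\pi^*G=G$, we have $\End(\pi^*G\otimes P)=\End(G)$. Replacing $G$ by a summand, we may thus assume that $\pi^*G\otimes P$ is a nonzero direct summand of $S(T)$. Being torsion-free on $Y$, it has support $Y$, so $Y+B=Y$. If $P|_B$ were trivial, then $P=\pi^*Q$ for some $Q\in\Pic^0(A/B)$, and $H^0(A,S(T))$ would contain $H^0(G\otimes Q)\ne0$. Hence $P=\cx_\rho\otimes\mathcal O_A$ for a character $\rho$ of finite order that is nontrivial on $\pi_1(B)$.
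\medskip

Next we show that $\cx_\rho$ occurs in $T_\cx$ along a general coset of $B$. Shrink $U$ so that $U\to\pi(U)$ is a topologically locally trivial fibration \cite[Cor.~5.1]{Ver}. Let $b\in\pi(U)$ be general, and set
$$B_b=\pi^{-1}(b),\qquad U_b=U\cap B_b,\qquad f_b:X_b=f^{-1}(B_b)\longrightarrow B_b.$$
Then $X_b$ is smooth of pure dimension $r+\dim B$, and $\omega_X|_{X_b}\simeq\omega_{X_b}$. The sheaves $\omega_X$ and $R^if_*\omega_X$ are generically flat over $\pi(Y)$, so $f_*\omega_X|_{B_b}\simeq f_{b*}\omega_{X_b}$. The restriction of $\pi^*G\otimes P$ to $B_b$ is a nonzero sum of copies of $P_b:=P|_{B_b}$. Projecting to one of them, we obtain
$$\lambda:f_{b*}\omega_{X_b}\longrightarrow P_b,$$
whose fiber $\lambda_y$ at a point $y\in U_b$ is a linear form on $H^{r,0}(X_y)$ that is nonzero on $F^rT_y$.

By Koll\'ar's theorem \cite[Thm.~3.1]{Kol}, the complex $Rf_{b*}\omega_{X_b}$ is the direct sum of its shifted cohomology sheaves. So $\lambda$ extends to a morphism $Rf_{b*}\omega_{X_b}\to P_b$. Since $\omega_{B_b}$ is trivial, Grothendieck duality gives
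$$\Hom(Rf_{b*}\omega_{X_b},P_b)=\Hom(\omega_{X_b},f_b^*P_b\otimes\omega_{X_b}[r])=H^r(X_b,f_b^*P_b).$$
We thus get a class in $H^r(X_b,f_b^*P_b)$ whose restriction to $X_y$ is Serre dual to $\lambda_y$. By Hodge theory on a finite \'etale cover trivializing $\rho$, this class lifts to a class $s\in H^r(X_b,f_b^*\cx_\rho)$. The maps $v\mapsto\int_{X_y}s\cup v$ form a morphism of local systems $T_\cx|_{U_b}\to\cx_\rho|_{U_b}$, which is nonzero on $F^rT_y$. By semisimplicity, $\cx_\rho|_{U_b}$ is a direct summand of $T_\cx|_{U_b}$.
\medskip

To conclude, let $\Pi$ be the image of $\pi_1(U_b,y)$ in $\pi_1(U,y)$. As $U_b$ is connected, $\Pi$ is normal with quotient $\pi_1(\pi(U),b)$. Let $\rho'$ be a Galois conjugate of $\rho$. The subspace of $T_{y}\otimes\cx$ on which $\Pi$ acts through $\rho'$ is stable under $\pi_1(U,y)$, because $\rho'$ is defined on that whole group. The corresponding local system has the form $\cx_{\rho'}\otimes\pi^*M$. The sum of these subspaces is nonzero and is defined over $\rat$; let $T_1\subseteq T$ be the resulting local system. It is stable under all endomorphisms of the local system $T$, so it is the image of a central idempotent of their algebra. The center of this algebra has Hodge type $(0,0)$ \cite[Cor.~4.2.8]{Del}. Thus $T_1$ is a subvariation, and $T_1=T$ since $T$ is simple.
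\end{proof}

\begin{cor}\label{C:image}
Let $\Gamma$ be a correspondence over $A$ with $\Gamma^*H^{n,0}(X)=0$. Then $\im\gamma=T'\oplus T''$, where $T'$ is a direct sum of twisted subvariations and $T''$ is a subvariation with $F^rT''=0$. If $r\le1$, then $T''=0$.
\end{cor}

\begin{proof}
By semisimplicity there is an endomorphism $e$ of $V$ such that $\gamma e$ is a projector onto $\im\gamma$. By Lemma~\ref{L:L2},
$$H^0(A,S(\im\gamma))=\gamma e\,H^0(X,\omega_X)\subseteq\Gamma^*H^{n,0}(X)=0.$$
Now apply Proposition~\ref{P:twisted} to the simple summands of $\im\gamma$. If $r\le1$, the Hodge types of $V$ are $(r,0)$ and $(0,r)$, so a subvariation with $F^r=0$ is zero.
\end{proof}

\section{Top forms and the coniveau filtration}

In this section we prove Theorem~\ref{T:main}(1), with the assumption $r\le2$ weakened to the following:
\begin{equation*}\tag{G}\label{E:G}
\parbox{0.82\textwidth}{For very general $y\in U$, every sub-Hodge structure of $H^r(X_y,\rat)$ with no component of type $(r,0)$ lies in $\coniveau^1H^r(X_y,\rat)$.}
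\end{equation*}
This is trivial for $r\le1$, and is the Lefschetz theorem on $(1,1)$-classes for $r=2$.

\subsection{The two kinds of summands}
We treat the summands $T'$ and $T''$ of Corollary~\ref{C:image} in turn. We normalize the intersection complex $\IC_Y(T)$ to be perverse.

\begin{lem}\label{L:acyclic}
If $T$ is twisted, then $H^i(A,\IC_Y(T))=0$ for all $i$.
\end{lem}

\begin{proof}
Intersection complexes commute with smooth pull-back and with tensoring by a local system on $A$. In the notation of Definition~\ref{D:twisted},
$$\IC_Y(T_\cx)\simeq\bigoplus_i\cx_{\rho_i}\otimes\pi^*\IC_{\pi(Y)}(M_i)[\dim B].$$
A nontrivial local system of rank one on a torus has no cohomology, so $R\pi_*\cx_{\rho_i}=0$. The projection formula gives $R\pi_*\IC_Y(T_\cx)=0$.
\end{proof}

\begin{lem}\label{L:spread}
Assume \eqref{E:G}, and let $T''\subseteq V$ be a subvariation with $F^rT''=0$. There is an ample divisor $D\subset X$ such that, after shrinking $U$, the restriction $T''_y\to H^r(X_y\setminus D,\rat)$ is zero for all $y\in U$.
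\end{lem}

\begin{proof}
The effective divisors $D_s$ in the fibers of $X_U\to U$ are parametrized by countably many irreducible varieties $S\to U$. After stratifying, we may assume that their complements form a topologically locally trivial fibration over each $S$ \cite[Cor.~5.1]{Ver}. The restriction of $T''$ to these complements is then a morphism of local systems on $S$, so it vanishes at every point of $S$ or at none. By \eqref{E:G} and countability, it vanishes on some $S$ that dominates $U$. Replace $S$ by a subvariety that is dominant and generically finite over $U$. The union of the $D_s$ then has dimension less than $n$, and we take for $D$ any ample divisor containing it.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(1)}\label{SS:coniveau}
Assume \eqref{E:G}. Write $\im\gamma=T'\oplus T''$ as in Corollary~\ref{C:image}, and take $D$ as in Lemma~\ref{L:spread}. Let $\mathcal K=Rf_*\rat[n]$, with perverse cohomology sheaves $\pH^i$. The class of $\Gamma$ in the Borel--Moore homology group $H_{2n}(X\times_AX,\rat)$ defines an endomorphism of $\mathcal K$, which induces $\Gamma^*$ on cohomology and $\gamma$ on $V$; see \cite{CH}.

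Let $P_i\subseteq H^n(X,\rat)$ be the image of $H^0(A,\ptau_{\le i}\mathcal K)$, and let $\eta$ be the class of a general hyperplane section $H$ of $X$. We use the decomposition theorem and the relative hard Lefschetz theorem \cite{BBD}. The first gives $P_i/P_{i-1}=H^{-i}(A,\pH^i)$, and likewise in other degrees. By the second, $\eta:\pH^{i-2}\to\pH^i$ is a split surjection for $i\ge1$. Hence
$$H^n(X,\rat)=P_0+\eta\cup H^{n-2}(X,\rat).$$
The image of the second term under $\Gamma^*$ is supported on the first projection of $|\Gamma|\cap(X\times H)$, which has dimension less than $n$. It remains to show that $\Gamma^*P_0\subseteq\coniveau^1H^n(X,\rat)$.
\medskip

Set $X^\circ=X_U\setminus D$. Shrink $U$ so that it is affine and $f^\circ:X^\circ\to U$ is topologically locally trivial, and let $W=R^rf^\circ_*\rat$. The base and the fibers of $f^\circ$ are affine, of dimensions $m$ and $r$. So truncation gives a morphism $Rf^\circ_*\rat[n]\to W[m]$, and this induces an isomorphism $H^n(X^\circ,\rat)\simeq H^m(U,W)$. Writing $j:U\to A$ for the inclusion, the restriction map $H^n(X,\rat)\to H^n(X^\circ,\rat)$ is therefore induced by a morphism $\mathcal K\to Rj_*W[m]$. Consider the composite
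\begin{equation}\label{E:composite}
\ptau_{\le0}\mathcal K\longrightarrow\mathcal K\xrightarrow{\ \Gamma^*\ }\mathcal K\longrightarrow Rj_*W[m].
\end{equation}
By adjunction it is determined by its restriction to $U$, which is
$$(\tau_{\le r}Rf_*\rat|_U)[n]\longrightarrow V[m]\xrightarrow{\ \gamma\ }(T'\oplus T'')[m]\longrightarrow W[m].$$
The last arrow vanishes on $T''[m]$. Since $\pH^0$ is semisimple, the component $V[m]\to T'[m]$ of $\gamma$ extends to a morphism $\pH^0\to\IC_Y(T')$. It follows that \eqref{E:composite} factors through $\IC_Y(T')$. By Lemma~\ref{L:acyclic} it is zero on cohomology, so $\Gamma^*P_0$ vanishes on $X^\circ$.\qed

\section{Top forms and zero-cycles}\label{S:cycles}

We now prove parts (2) and (3) of Theorem~\ref{T:main}. It is convenient to use the local system $V^\vee$ with stalks $H_r(X_y,\rat)$, on which $\Gamma$ acts by the transpose $\gamma^\vee=(\Gamma_{y*})_y$. As $r\le1$, Corollary~\ref{C:image} shows that
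\begin{equation}\label{E:decomp}
\im\gamma^\vee=T_1\oplus\dots\oplus T_k
\end{equation}
with each $T_j$ a twisted subvariation of $V^\vee$.

\subsection{Translating a twisted local system}
Let $T$ be twisted, with $B$, $U$ and $\rho_i$ as in Definition~\ref{D:twisted}. Let $N>0$ be a multiple of the orders of the $\rho_i$. Define $p,a:B\times A\to A$ by $p(b,y)=y$ and $a(b,y)=y+Nb$, and set
$$\Omega=p^{-1}(U)\cap a^{-1}(U).$$
This is a Zariski open subset of $B\times U$. It contains $\{t\}\times U$ for every $t\in B[N]$, and there $p=a$.

\begin{lem}\label{L:theta}
There is an isomorphism $\theta:p^*T\to a^*T$ of $\rat$-local systems on $\Omega$ whose restrictions $\theta_t\in\End(T)$ to $\{t\}\times U$ satisfy
$$\theta_0=\operatorname{id}\qquad\text{and}\qquad\sum_{t\in B[N]}\theta_t=0.$$
\end{lem}

\begin{proof}
On $B\times A$ the local systems $p^*\cx_{\rho_i}$ and $a^*\cx_{\rho_i}$ are isomorphic, and we choose the isomorphism that is the identity on $\{0\}\times A$. On $\{t\}\times A$ it is multiplication by $\rho_i(t)$, where we identify $B[N]$ with $\pi_1(B)/N$. Since $\pi\circ p=\pi\circ a$, these isomorphisms define $\theta$ over $\cx$. It is rational along $\{0\}\times U$, hence on all of the connected variety $\Omega$. The sum vanishes because each $\rho_i$ is a nontrivial character of $B[N]$.
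\end{proof}

\subsection{Proof of Theorem~\ref{T:main}(2)}
Let $\mathcal J\to U$ be the abelian scheme with fibers $\Pic^0(X_y)$. By \eqref{E:decomp}, the class $\Gamma_{y*}z$ lies in the sum of the abelian subvarieties of $\mathcal J_y$ attached to the $T_j$, tensored with $\rat$. Its image in $\CH_0(X)_\rat$ is $\Gamma_*z$. So it suffices to prove the following: if $\mathcal J_T\subseteq\mathcal J$ is the abelian subscheme attached to a twisted subvariation $T$, then the homomorphism $\iota:\mathcal J_{T,y}(\cx)\to\CH_0(X)_\rat$ is zero for all $y\in U$.

Let $\Omega_y=\{b\in B:y+Nb\in U\}$. Over $\Omega_y$, the isomorphism $\theta$ trivializes the local system $a^*T$, and hence its integral lattice. By the theorem of the fixed part it trivializes the variation of Hodge structure. It thus comes from an isomorphism of abelian schemes $\mathcal J_{T,y}\times\Omega_y\simeq a^*\mathcal J_T$ \cite[4.1.2 and 4.4.3]{Del}, which we also call $\theta$.

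For $w\in\mathcal J_{T,y}(\cx)$, we obtain an algebraic section $b\mapsto\theta_b(w)$ of $a^*\mathcal J$. A positive multiple of it is represented by a divisor on the family of curves $X_U\times_U\Omega_y$, since the obstruction lies in a Brauer group and is torsion. Taking the closure of this divisor in $B\times X$ and dividing, we get $Z\in\CH^n(B\times X)_\rat$ with $Z_*[b]=\iota(\theta_b(w))$ for all $b\in\Omega_y$. By Fact~\ref{F:torsion} and Lemma~\ref{L:theta},
$$|B[N]|\cdot\iota(w)=\sum_{t\in B[N]}Z_*[t]=\iota\Big(\sum_{t\in B[N]}\theta_t(w)\Big)=0.$$
Hence $\iota(w)=0$.\qed

\subsection{Proof of Theorem~\ref{T:main}(3)}
Here $X_U\to U$ is finite \'etale, and $V^\vee_y$ is the vector space with basis $X_y$. An endomorphism of $V^\vee$ is given by its matrix entries, that is, by a locally constant function on $X_U\times_UX_U$. It is therefore the same thing as an $n$-cycle on $X_U\times_UX_U$, and $\gamma^\vee$ corresponds to the restriction of $\Gamma$. Use \eqref{E:decomp} to write $\gamma^\vee=\sum\gamma_j$ with $\im\gamma_j\subseteq T_j$. Let $\Gamma_j$ be the closure in $X\times_AX$ of the cycle corresponding to $\gamma_j$, and set $D=X\setminus X_U$. Then $\Gamma-\sum\Gamma_j$ is supported on $D\times_AD$.

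Fix $j$ and apply Lemma~\ref{L:theta} to $T_j$. Let
$$E=\{(b,x,x')\in B\times X\times X:\ f(x')=f(x)+Nb\}.$$
The map $(b,x,x')\mapsto(b,f(x))$ is finite \'etale over $\Omega$. As above, the morphism $\theta\circ p^*\gamma_j:p^*V^\vee\to a^*V^\vee$ defines a cycle on the preimage of $\Omega$. Let $Z$ be its closure in $E$. For $t\in B[N]$, the refined Gysin fiber $Z_t$ lies in $\CH_n(X\times_AX)_\rat$, and over $U$ it is the cycle corresponding to $\theta_t\gamma_j$. Therefore $Z_0-\Gamma_j$ and $\sum_tZ_t$ are supported on $D\times_AD$. By Fact~\ref{F:torsion}, all the $Z_t$ have the same class in $\CH^n(X\times X)_\rat$. So $\Gamma_j$ is rationally equivalent on $X\times X$ to a cycle supported on $D\times_AD$, and the same then holds for $\Gamma$.

Such a cycle acts as zero on $\CH_0(X)_\rat$, which is generated by the points of $X_U$. If $f$ is finite, then $\dim(D\times_AD)<n$ and the cycle is zero.\qed

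\section{Applications to threefolds, fourfolds and zero-cycles}

\subsection{Threefolds and Mazur's question}\label{SS:Mazur}

\begin{proof}[Proof of Theorem~\ref{T:threefolds}]
Suppose first that $X_\cx$ has a Gorenstein minimal model $X'$. Riemann--Roch gives $24\chi(\mathcal O_{X'})=-K_{X'}\cdot c_2(X')$ \cite[\S10]{Rei}, and $K_{X'}\cdot c_2(X')\ge0$ by Miyaoka's theorem \cite{Miy}. As $X'$ has rational singularities and $p_g(X)=0$, this reads
$$1-q(X)+h^{2,0}(X)\le0.$$
So $q(X)>0$ in both cases of the theorem, and the general fibers of the Albanese map have dimension at most two. Theorem~\ref{T:main}(1), applied to the diagonal, gives $H^3(X_\cx,\rat)=\coniveau^1H^3(X_\cx,\rat)$. In the other degrees, the generalized Hodge conjecture holds for every threefold, by the Lefschetz theorem on $(1,1)$-classes and the hard Lefschetz theorem.

The image $J^3_a(X_\cx)$ of $\psi^2$ is the subtorus attached to $\coniveau^1H^3$, so it equals $J^3(X_\cx)$. In codimension two the isogeny $J^3_W\to J^3_a$ is an isomorphism, by the universality of $\psi^2$ \cite[Thm.~C]{Mur}. Thus $\coniveau^1H^3(X_\cx,\integ(2))_\tau=H^3(X_\cx,\integ(2))_\tau$. Finally, by \cite[Thm.~B and Cor.~C]{ACMVwalker}, the abelian variety $J^3_W(X_\cx)$ has a model over $K$ whose $\ell$-adic Tate module is $\coniveau^1H^3_{\mathrm{\acute et}}(X_\cx,\integ_\ell(2))_\tau$ for all $\ell$.
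\end{proof}

\subsection{The Hodge conjecture in dimension four}

\begin{proof}[Proof of Corollary~\ref{C:Hodge}]
We take for $f$ the Albanese map and for $\Gamma$ the diagonal. If the Albanese dimension is at least two, then $r\le2$ and \eqref{E:G} holds. Otherwise $K_X$ is nef, and $Y$ is a curve generating an abelian variety of dimension at least two. Such a curve is stable under no nonzero abelian subvariety, so $U$ carries no nonzero twisted local system. By Corollary~\ref{C:image}, $F^3V=0$. The components of a general fiber are then smooth threefolds with nef canonical bundle and $p_g=0$, and \eqref{E:G} holds by Theorem~\ref{T:threefolds}.

In both cases \S\ref{SS:coniveau} gives $H^4(X,\rat)=\coniveau^1H^4(X,\rat)$. So there is a divisor with a resolution $\widetilde D$ such that the Gysin map $H^2(\widetilde D,\rat(-1))\to H^4(X,\rat)$ is onto. By semisimplicity, every Hodge class in $H^4(X,\rat)$ comes from a Hodge class in $H^2(\widetilde D,\rat)$, and is therefore algebraic. The other degrees follow from the two Lefschetz theorems.
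\end{proof}

\subsection{Zero-cycles and the Walker Abel--Jacobi map}

\begin{proof}[Proof of Corollary~\ref{C:Bloch}]
Let $f$ be the composite $X\to Z\to\Alb(Z)$.

In case (1) we have $r=0$. Let $d$ be the degree of $g$, and let $\Gamma$ be a cycle on $X\times_ZX$ representing $\Delta_X-\frac1d(g\times g)^!\Delta_Z$. It acts as $1-\frac1dg^*g_*$. The injection $g^*$ on top forms is bijective by hypothesis, so $\Gamma^*H^{n,0}(X)=0$. Since $g_*g^*=d$, both assertions follow from Theorem~\ref{T:main}(3).

In case (2) we have $r=1$, and the components of the general fibers of $f$ are the general fibers of $g$. Let $H$ be an ample class, of degree $d$ on these. Then $\sigma(z)=\frac1dH\cdot g^*z$ is a right inverse of $g_*$. Theorem~\ref{T:main}(2), applied to the diagonal, gives $[x]=\sigma(g_*[x])$ for general $x\in X$. So $\sigma$ is onto.

Finally, let $X$ have maximal Albanese dimension and $p_g(X)=1$. The Gauss map of its Albanese image is then constant, so the Albanese map is surjective and case (1) applies to it. The groups of zero-cycles of degree zero are divisible, and the Albanese map is bijective on their torsion by Roitman's theorem \cite{Roi}. The isomorphism thus holds integrally.
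\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:Walker}]
A smooth ample divisor $H\subset X$ meets every component of a general Albanese fiber. By Theorem~\ref{T:main}(2), the map $\CH_0(H)_\rat\to\CH_0(X)_\rat$ is onto. The image in $\CH_0(X)$ of the cycles of degree zero on $H$ is divisible, and contains all torsion by Roitman's theorem. Hence $\CH_0(H)\to\CH_0(X)$ is onto.

If $\CH_0(X)$ is supported on a surface, then homological and algebraic equivalence agree in codimension two \cite[Thm.~1]{BS}. If it is supported on a threefold, then $\psi_W^3$ is bijective on torsion and universal \cite[Thm.~1.1]{Suz}.
\end{proof}

\subsection{Further remarks}\label{SS:remarks}

\begin{rem}[Twisted summands occur in general type]
For $i=1,2$, let $C_i\to E_i$ be a connected $(\integ/2)^2$-cover of an elliptic curve, with one nontrivial character $\epsilon_i$ unramified and another, $\chi_i$, ramified. Then $\epsilon_i$ does not occur in $H^{1,0}(C_i)$. Let $(\integ/2)^4$ act on a bielliptic curve $C_3$ of genus two so that the characters of $H^{1,0}(C_3)$ are $\epsilon_1\chi_2$ and $\chi_1\epsilon_2$. The action on $C_1\times C_2\times C_3$ is free in codimension one, and the quotient has canonical singularities. A resolution is thus a threefold of general type with $p_g=0$, fibered over $E_1\times E_2$ in curves of genus two. Its variation $V$ has two summands, twisted along $E_1$ and along $E_2$ respectively.
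\end{rem}

\begin{rem}[The remaining threefolds]
A threefold for which \eqref{E:star} fails is not uniruled and has $p_g=q=0$, so that $\chi(\mathcal O)\ge1$. By the formula of \cite[\S10]{Rei} and Miyaoka's theorem, the indices $r_i$ in the basket of singularities of a minimal model then satisfy $\sum(r_i-1/r_i)\ge24$. We prove nothing about such threefolds.
\end{rem}

\begin{rem}[Lower degrees]
The restriction to degree $n$ in Theorem~\ref{T:main}(1) would be hard to remove. Let $W$ be a threefold without nonzero holomorphic forms of positive degree, let $A$ be an abelian surface, and let $X\subset W\times A$ be a smooth ample divisor. Then $X\to A$ has $r=2$, and $H^{3,0}(X)=0$. The equality $H^3(X,\rat)=\coniveau^1H^3(X,\rat)$ would imply \eqref{E:star} for $W$.
\end{rem}

\end{document}
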